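\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\F{\mathbb F}
\def\A{\mathbb A}\def\PP{\mathbb P}
\def\Ql{\bar{\mathbb Q}_l}\def\Kbar{\bar K}
\def\cO{\mathcal O}\def\m{\mathfrak m}
\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cF{\mathcal F}\def\cL{\mathcal L}
\def\cU{\mathcal U}\def\cX{\mathcal X}\def\cY{\mathcal Y}
\newcommand{\tube}[1]{\mathopen]#1\mathclose[}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
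\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title{Frobenius fixed points and bad reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be any variety over a local field $K$, and $\sigma$ a Frobenius element of the absolute Galois group. We prove that the trace of $\sigma^{-1}$ on the compactly supported $l$-adic cohomology of $X$ is the number of fixed points of $\sigma$ on $X(\Kbar)$. This set is usually infinite, but we show that there are exactly two ways of counting such sets which obey the addition and multiplication rules; they give the traces of $\sigma^{-1}$ and $\sigma$. No model of $X$ and no tameness assumption is needed.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a non-Archimedean local field\footnote{Complete, with finite residue field, of either characteristic.} of residue characteristic $p$, and let $X/K$ be a variety\footnote{A separated scheme of finite type.}. We want to read off the action of $G_K=\Aut(\Kbar/K)$ on the $l$-adic cohomology of $X$ from the points of $X$. Here $\Kbar$ is an algebraic closure and $l\ne p$.

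For a curve, T.~and V.~Dokchitser and Morgan \cite{DDM} do this on the special fibre of a semistable model over an extension of $K$. A Frobenius element acts there by lifting, acting and reducing, and its trace is found by counting fixed points. In higher dimension semistable models are not known to exist. We show that the reduction step can be left out: one can count the fixed points on $X(\Kbar)$ itself.

Call $\sigma\in G_K$ a \emph{Frobenius element} if it acts on the residue field of $\Kbar$ as $x\mapsto x^q$ for some $q>1$. Put
$$
  L=\Kbar^\sigma,\qquad\text{so that}\qquad X(L)=X(\Kbar)^\sigma,
$$
and write $\cO\supset\m$ for the valuation ring of $L$ and its maximal ideal. A subset of $L^n$ is \emph{definable} if it is built from sets $\{|f|\le|g|\}$, with $f,g$ polynomials over $L$, by finitely many unions, complements and coordinate projections. Definable subsets of $X(L)$ are obtained by cutting $X$ into affine pieces, and a map is definable if its graph is.

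\begin{definition}[{\cite{KS}}]
A \emph{strong Euler characteristic} on $L$ with values in a field $R$ assigns an element $e(S)\in R$ to every definable set $S$, so that
\begin{enumerate}
\item[(i)] $e(\text{point})=1$ and $e(S\sqcup T)=e(S)+e(T)$;
\item[(ii)] if $h\colon S\to T$ is definable and $e(h^{-1}(t))=r$ for all $t\in T$, then $e(S)=r\,e(T)$.
\end{enumerate}
In particular $e$ is multiplicative and invariant under definable bijections. A function $\phi$ from a definable set to an extension of $R$ is \emph{definable} if it has finite image and definable level sets, and then we put $\int\phi\,de=\sum_r r\,e(\phi^{-1}(r))$.
\end{definition}

Traces on cohomology below are alternating sums over all degrees. We normalise the Galois action so that $\sigma^{-1}$ acts on $H^2(\PP^1_{\Kbar},\Q_l)$ by $q$.

\begin{theorem}\label{main}
Let $\sigma\in G_K$ be a Frobenius element and $L=\Kbar^\sigma$.
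\begin{enumerate}
\item There are exactly two strong Euler characteristics $\chi,\chi^\dagger$ on $L$ with values in a given field of characteristic $0$. They take values in $\Z[1/p]$, do not depend on that field, and are distinguished by $\chi(\m)=1$ and $\chi^\dagger(\m)=1/q$.
\item For every variety $X/K$ and every $l\ne p$,
$$
  \Tr\bigl(\sigma^{-1}\,|\,H^*_c(X_{\Kbar},\Q_l)\bigr)=\chi(X(L)),\qquad
  \Tr\bigl(\sigma\,|\,H^*_c(X_{\Kbar},\Q_l)\bigr)=\chi^\dagger(X(L)).
$$
\item Integration against $\chi$ along the fibres of a definable map takes definable functions to definable functions, and satisfies Fubini's theorem. For every constructible $\Ql$-sheaf $\cF$ on $X$, the function $t_\cF(x)=\Tr(\sigma^{-1}\,|\,\cF_{\bar x})$ on $X(L)$ is definable, and
$$
  \Tr\bigl(\sigma^{-1}\,|\,H^*_c(X_{\Kbar},\cF)\bigr)=\int_{X(L)}t_\cF\,d\chi .
$$
\item Let $\cX/\cO_K$ be any separated scheme of finite type with generic fibre $X$. For $y\in\cX(\F_q)$, let $\tube y\subset\cX(\cO)$ be the set of points reducing to $y$. Then the nearby cycles satisfy
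$$
  \Tr\bigl(\sigma^{-1}\,|\,(R\Psi\cF)_{\bar y}\bigr)=\int_{\tube y}t_\cF\,d\chi .
$$
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor1}
The class of $\sum_i(-1)^iH^i_c(X_{\Kbar},\Q_l)$ in the Grothendieck group of $G_K$-representations is determined by the sets $X(\Kbar^\sigma)$ up to definable bijection, as $\sigma$ runs over the Frobenius elements. If the trace of one such $\sigma^{-1}$ is non-zero, then $\sigma$ fixes a point of $X(\Kbar)$.
\end{corollary}

\begin{corollary}\label{cor2}
Suppose that $K$ has characteristic $0$ and that $X$ is smooth, proper and geometrically connected, with $H^i(X,\cO_X)=0$ for $i>0$. Then $\chi(X(L))\equiv1\bmod q$. In particular $X$ has a point over every maximal totally ramified extension of $K$.
\end{corollary}

\begin{remark}
Part (2) is the analogue, at a finite place with arbitrary reduction, of the fact that the trace of complex conjugation on $H_c^*(X(\mathbb C),\Q)$ is the compactly supported Euler characteristic of $X(\mathbb R)$. The passage to $L$ is essential: $\Q_p$ has no Euler characteristic at all \cite{CH}.

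Like any trace formula, Theorem \ref{main} sees only the alternating sum of the semisimplified cohomology groups. For smooth projective curves and smooth complete intersections this isolates the middle degree. In general it says nothing about the monodromy operator or the individual $H^i$, and we prove nothing about the weight--monodromy conjecture or independence of $l$ degree by degree.
\end{remark}

\begin{remark}
Formulae that express traces of monodromy through points of the generic fibre are due to Denef--Loeser \cite{DeL}, Nicaise--Sebag \cite{NS}, Nicaise \cite{Ni} and Hrushovski--Loeser \cite{HL}. They assume residue characteristic $0$ or a tameness condition, and can fail otherwise \cite{Ni}. The integration theory of Hrushovski--Kazhdan \cite{HK} in residue characteristic $0$ also produces a pair of Euler characteristics. Johnson \cite{Jo} constructs strong Euler characteristics on pseudofinite fields by reduction to curves, and finds there a pair $\chi,\chi^\dagger$ whose notation we borrow.

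That the first trace in (2) is an integer independent of $l$ is due to Ochiai \cite{Oc}. Zheng \cite{Zh} proves that compatible systems over local fields are stable under the six operations and nearby cycles. Our Theorem \ref{vanishing} is a version for a \emph{single} Frobenius element of his result for $Rf_!$, and like him we use the twisting trick of Deligne--Lusztig \cite{DL}. Fixed fields of Frobenius elements are used to recover Weil representations in \cite{DD}. The model theory that we need rests on Kuhlmann's theorem on tame fields \cite{Ku}; for elimination results like Proposition \ref{elim} see also Anscombe--Boissonneau \cite{AB}. Finally, Kartas \cite{Ka} obtains the points in Corollary \ref{cor2} for rationally connected varieties, and the congruence is a counterpart of that of \cite{BER}, which requires a regular model.
\end{remark}

The following two examples show how one computes with Theorem \ref{main}.

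\begin{example}
An open ball $a+b\m$ has $\chi=1$. A closed ball $a+b\cO$ is a union of $q$ open ones, so it has $\chi=q$, and an open annulus has $\chi=1-q$. Let $C$ be a curve with a regular semistable model whose special fibre has $n_0$ smooth points, $n_+$ split nodes and $n_-$ non-split nodes over $\F_q$. Sorting the points of $C(L)$ by their reduction (Lemma \ref{curves}) gives the familiar formula
$$
  1+q-\Tr\bigl(\sigma^{-1}\,|\,H^1(C_{\Kbar},\Q_l)\bigr)=n_0+(1-q)n_++(1+q)n_- .
$$
Wild ramification produces sets of another kind, and denominators. If $K\supset\Q_p(\mu_p)$, the $p$th power map on $1+\m$ is $p$-to-one onto its image, so the image has $\chi=1/p$.
\end{example}

\begin{example}
We compute a wildly ramified representation in any dimension. Let $p$ be odd, $K\supset\Q_p(\mu_{p^r})$ with $r\ge1$, and let $\cL$ be the Kummer sheaf on $\mathbb G_m$ attached to a faithful character of $\mu_{p^r}$. Then $\psi=t_\cL$ is a character of $L^\times$ whose kernel is the group of $p^r$th powers. Let $\lambda=p^r(\zeta_p-1)$ and choose $s\in L$ with $|s|^2=|\lambda|$. From
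$$
  (1+(\zeta_p-1)z)^{p^r}\equiv1+\lambda(z-z^p)\mod\lambda\m
$$
and Hensel's lemma, $\theta(a)=\psi(1+s^2a)$ is a non-trivial character of $\cO/\m=\F_q$. Put $g=\sum_{z\in\F_q}\theta(z^2)$, and let $\eta$ be the quadratic character of $\F_q^\times$, inflated to $\cO^\times$.

Let $\cX/\cO_K$ be smooth and proper of relative dimension $d$, let $\cD$ be a relative strict normal crossings divisor, and let $f$ be a unit on $\cU=\cX\setminus\cD$. Suppose that the order of $f$ along each component of $\cD$ is prime to $p$, and that its critical points on the special fibre of $\cU$ are non-degenerate. We claim that
\begin{equation}\label{phase}
  \Tr\bigl(\sigma^{-1}\,|\,H^*_c(\cU_{\Kbar},f^*\cL)\bigr)
  =g^d\sum_c\psi(f(c))\;\eta\Bigl(\det\frac{\Hess_cf}{2f(c)}\Bigr),
\end{equation}
where $c$ runs over the critical points of $f$ in $\cU(\cO)$.

By Theorem \ref{main}(3) we must integrate $\psi(f)$ over each $\tube y$, $y\in\cX(\F_q)$, and coordinates on the henselisation at $y$ identify $\tube y$ with $\m^d$. If $y\in\cD$, coordinates can be chosen so that $f$ is a monomial with exponents prime to $p$. If $y\notin\cD$ is not critical, they can be chosen so that $f$ is a constant times $1+x_1$. In both cases the integral vanishes, since multiplying $x_1$, respectively $1+x_1$, by a suitable element of $1+\m$ multiplies the integrand by a constant other than $1$.

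A critical $y$ lifts to a unique $c$, and the Morse lemma gives $f=f(c)(1+Q(x))$ with $Q=\sum a_ix_i^2$, $a_i\in\cO^\times$. Write $|x|=\max|x_i|$. On the region $|x|>|s|$ put $x\sim x+h$ if $|h|\le|s|^2/|x|$. Each class has $\chi=q^d$, and on it
$$
  \psi(1+Q(x+h))=\psi(1+Q(x))\;\theta\bigl(2s^{-2}\textstyle\sum a_ix_ih_i\bigr)
$$
is a multiple of a non-trivial character of $h$, so has integral $0$. By Fubini for the two projections of the equivalence relation, the region contributes $0$. The remaining region $s\cO^d$ contributes $\psi(f(c))\sum_{z\in\F_q^d}\theta(Q(z))=\psi(f(c))\eta(\prod a_i)g^d$. This proves \eqref{phase}.

No model of the cover $z^{p^r}=f$ was used. For $d=1$ and $f=x^a(1-x)^b$ one gets a local formula for Jacobi sum characters, of the kind that Coleman and McCallum \cite{CM} derive from the stable reduction of Fermat curves.
\end{example}

\subsection*{Layout}
In \S\ref{sfield} we describe $L$ and express its definable sets through point counts in finite fibres. In \S\ref{strace} we show that trace functions are definable, and that the trace function of a sheaf on $X(L)$ determines the trace on its cohomology. In \S\ref{scount} we deduce Theorem \ref{main} and its corollaries.

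\section{The fixed field}\label{sfield}

\begin{notation}
Fix $\sigma$, and write $\Phi=\sigma^{-1}$ and $L_m=\Kbar^{\sigma^m}$. A \emph{level} is a finite extension of $K$ inside $L$ with residue field $\F_q$.
\end{notation}

\begin{lemma}\label{field}
\textup{(1)} The field $L$ is perfect and Henselian, with residue field $\F_q$ and divisible value group. Its finite extensions are the $L_m$, and they are unramified. Every smooth projective conic over $L$ is isomorphic to $\PP^1$.

\textup{(2)} The field $L$ is the directed union of the levels, and every finite extension of $K$ lies in an unramified extension of a level.
\end{lemma}

\begin{proof}
The closure of $\langle\sigma\rangle$ is a quotient of $\hat\Z$ and surjects onto $\Gal(\bar\F_q/\F_q)\cong\hat\Z$, so it maps isomorphically onto it. The extension $\Kbar/L$ is Galois with this group. Hence $L$ is perfect, and $\Kbar$ is generated over $L$ by the roots of unity of order prime to $p$. This gives everything except the statement on conics, which holds because the Brauer group $H^2(\hat\Z,\Kbar^\times)$ vanishes, $\Kbar^\times$ being divisible.
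\end{proof}

\begin{remark}\label{hensel}
Let $\cX'\to\cX$ be an \'etale morphism of separated schemes of finite type over the integers of a level, taking $y'\in\cX'(\F_q)$ to $y$. As $\cO$ is Henselian, it induces a definable bijection $\tube{y'}\to\tube y$. So up to definable bijection, $\tube y$ depends only on the henselisation of $\cX$ at $y$.
\end{remark}

\begin{definition}
The \emph{counting function} of a quasi-finite morphism $Y\to X$ of $L$-varieties is $n_Y(x)=\#Y_x(L)$, for $x\in X(L)$. It is a definable function.
\end{definition}

\begin{proposition}\label{elim}
The indicator function of a definable subset of $X(L)$ is a $\Q$-linear combination of counting functions.
\end{proposition}

\begin{proof}
We may assume that $X=\A^n$. For $f\in L[x_1,\dots,x_n,z]$ consider the \emph{root set}
$$
  R_f=\{x\in L^n: f(x,z)=0\text{ for some }z\in L\}.
$$
Let $Z\subset\A^n$ be the locus where $f(x,\cdot)$ vanishes identically, and $Y$ the hypersurface $f=0$ over its complement. The indicator function of $R_f$ is $n_Z+P(n_Y)$, where $P\in\Q[T]$ satisfies $P(0)=0$ and $P(1)=\dots=P(\deg f)=1$. The span of the counting functions is a ring, since $n_Yn_{Y'}=n_{Y\times_XY'}$. It therefore suffices to show that every definable set is a Boolean combination of root sets. By compactness, this amounts to the following: if $M$ is an elementary extension of the valued field $L$, and $a,b\in M^n$ lie in the same root sets, then $a$ and $b$ have the same type over $L$.

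For each $m$, every polynomial of degree $m$ over $L$ splits in $L_{m!}$. This is a first order statement, so $\bar M=M\Kbar$ and $G_M\to G_L$ is an isomorphism. Let $F_a$ be the relative algebraic closure of $L(a)$ in $M$. It is perfect and Henselian with residue field $\F_q$. The map $G_M\to G_{F_a}$ is onto, so $G_{F_a}\to G_L$ is an isomorphism as well. Thus all algebraic extensions of $F_a$ and of $M$ are unramified. In particular both are tame fields, with non-trivial divisible value groups.

By \cite[Thm.~1.4]{Ku}, an extension of tame fields is elementary as soon as the extensions of value groups and of residue fields are. The theory of non-trivial divisible ordered abelian groups is model complete, so $F_a$ is an elementary substructure of $M$. The same holds for $F_b$.

By assumption there is an $L$-isomorphism $L(a)\cong L(b)$ with $a\mapsto b$, under which a polynomial has a root in $F_a$ if and only if it has one in $F_b$. So every finite separable subextension of $F_a/L(a)$ embeds into $F_b$. By compactness, and because $F_b$ is perfect, so does $F_a$. By symmetry, and as the extensions are algebraic, this embedding is an isomorphism.

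It also respects the valuations. Indeed, two Henselian valuation rings of a field whose residue fields are not separably closed are comparable \cite[\S4.4]{EP}, and if the residue fields are finite the rings must then be equal. Hence $a$ and $b$ have the same type.
\end{proof}

\section{Trace functions}\label{strace}

\begin{notation}
A \emph{sheaf} on an $L$-variety $X$ will mean a constructible $\Ql$-sheaf on a descent of $X$ to some level; we raise the level freely. A \emph{virtual sheaf} is a formal $\Ql$-linear combination of sheaves, and a bounded complex is identified with the alternating sum of its cohomology sheaves. Put
$$
  t_\cF(x)=\Tr(\Phi\,|\,\cF_{\bar x})\quad(x\in X(L)),\qquad
  \Lambda(X,\cF)=\Tr\bigl(\Phi\,|\,H_c^*(X_{\Kbar},\cF)\bigr),
$$
extended linearly, and $\Lambda(X)=\Lambda(X,\Ql)$. Define $t^\dagger$ and $\Lambda^\dagger$ in the same way with $\sigma$ in place of $\Phi$.
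\end{notation}

For a morphism $f\colon X\to B$ and $b\in B(L)$, base change and the Leray spectral sequence give
\begin{equation}\label{push}
  t_{Rf_!\cF}(b)=\Lambda(X_b,\cF),\qquad \Lambda(B,Rf_!\cF)=\Lambda(X,\cF),
\end{equation}
and likewise with $\dagger$. In particular $n_Y=t_{f_!\Ql}=t^\dagger_{f_!\Ql}$ for $f\colon Y\to X$ quasi-finite.

If $\cX$ is proper over the integers of a level, with generic fibre $X$, then
\begin{equation}\label{nearby}
  \Lambda(X,\cF)=\sum_{y\in\cX(\F_q)}\Tr\bigl(\Phi\,|\,(R\Psi\cF)_{\bar y}\bigr).
\end{equation}
Indeed, $R\Psi\cF$ computes the cohomology of $X_{\Kbar}$. Restricting its Galois action to $G_L\cong\Gal(\bar\F_q/\F_q)$ makes it a complex on $\cX_{\F_q}$, to which Grothendieck's trace formula applies.

\subsection{Twisting and small sheaves}

\begin{remark}\label{twist}
Let $X'\to X$ be a torsor under a finite group $G$, defined over a level $K'$. For $g\in G$ let $\pi_g\colon X_g\to X$ be the unramified twist of $X'$ on whose $\Kbar$-points $\sigma$ acts by $z\mapsto g^{-1}\sigma(z)$. It is isomorphic to $X'$ over $K'^{\,\mathrm{nr}}$.

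A point $x\in X(L)$ lies in $\pi_g(X_g(L))$ precisely when the action of $\sigma$ on $X'_{\bar x}$ is given by the conjugacy class of $g$. Its preimages then form one free orbit of the centraliser $Z_G(g)$. Moreover, averaging over $G$ projects $H_c^*(X'_{\Kbar},\cF)$ onto $H_c^*(X_{\Kbar},\cF)$, so
\begin{equation}\label{average}
  \Lambda(X,\cF)=\frac1{|G|}\sum_{g\in G}\Lambda(X_g,\pi_g^*\cF),
\end{equation}
and likewise with $\dagger$.
\end{remark}

\begin{definition}
A lisse sheaf on a variety $V$ over a level $K'$ is \emph{small} if it has a lattice whose reduction modulo $l^2$ becomes constant on $V\otimes K'^{\,\mathrm{nr}}$.
\end{definition}

\begin{lemma}\label{local}
Let $\cY$ be a regular flat scheme of finite type over the integers of a level, $\cD$ a normal crossings divisor containing the special fibre, and $\cF$ a small sheaf on $V=\cY\setminus\cD$. Let $y$ be a closed point of the special fibre, and $V_y=\Spec\cO^h_{\cY,y}\setminus\cD$. Then $\cF|_{V_y}$ has a filtration whose graded pieces extend to lisse sheaves on $\Spec\cO^h_{\cY,y}$.

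In particular, for $x\in V(L_m)$ reducing to $y$, the eigenvalues of $\Phi^m$ on $\cF_{\bar x}$ depend only on $m$ and $y$.
\end{lemma}

\begin{proof}
This is Grothendieck's monodromy argument. Let $I$ be the kernel of $\pi_1(V_y)\to G_{k(y)}$, that is, the fundamental group of the complement of $\cD$ in the strict henselisation. Since $\cF$ is small, $I$ acts through a pro-$l$ group. By Abhyankar's lemma it therefore acts through a quotient $\Z_l(1)^a$, on which a lift of Frobenius acts as the $|k(y)|$th power.

Hence the eigenvalues of any element of $I$ are permuted by this power map, and so are roots of unity. They are congruent to $1$ modulo $l^2$, so they equal $1$. Thus $I$ acts by commuting unipotent operators, and taking successive $I$-invariants gives the filtration.

For the last claim, the valuation ring of $L_m$ is Henselian, so $x$ factors through $V_y$, and the image of $\Phi^m$ in $G_{k(y)}$ is the inverse of the $q^m$th power map.
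\end{proof}

\begin{proposition}\label{definable}
For every virtual sheaf $\cF$ on $X$, the functions $t_\cF$ and $t_\cF^\dagger$ are definable.
\end{proposition}

\begin{proof}
We may suppose that $\cF$ is a sheaf, and work over a level $K'$. By Noetherian induction it is enough to treat some non-empty open subset of $X$. So let $X$ be affine, integral and normal, and $\cF$ lisse with a chosen lattice. Let $X_1\to X$ be a connected finite \'etale cover trivialising the lattice modulo $l^2$.

By de Jong's theorem \cite[Thm.~6.5]{dJ} there is an alteration $V\to X_1$ with $V=\cY\setminus\cD$, where $\cY$ is regular, flat and projective over $\cO_{K'}$, and $\cD$ is a normal crossings divisor containing the special fibre. Over a dense open $X^\circ\subset X$ the map $V\to X$ is finite and flat, of degree $d$ say. Put $m=d!$. Every $x\in X^\circ(L)$ lifts to $V(L_m)$, and the lift reduces to a point of the finite set $\cY(\F_{q^m})$. By Lemma \ref{local} the eigenvalues of $\Phi^m$ on $\cF_{\bar x}$ lie in a finite set independent of $x$. So do those of $\Phi$, and therefore $t_\cF$ and $t^\dagger_\cF$ have finite image on $X^\circ(L)$.

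These finitely many values are distinct modulo $l^N$ for some $N$. Let $X'\to X$ be a $G$-torsor trivialising the lattice modulo $l^N$. Each level set on $X^\circ(L)$ is then a union of sets $\pi_g(X_g(L))\cap X^\circ(L)$, and these are definable.
\end{proof}

\subsection{Curves}

\begin{lemma}\label{curves}
Let $C/L$ be a smooth projective geometrically connected curve and $U\subset C$ a dense open subset. Over some level, $C$ has a regular proper model $\cC$ with reduced nodal special fibre, in which the closure of $C\setminus U$ is \'etale over the base. For $y\in\cC(\F_q)$, the set $\tube y$ is in definable bijection with
$$
\begin{cases}
  \m&\text{if $y$ is a smooth point,}\\
  \m\setminus\varpi\cO&\text{if $y$ is a split node,}\\
  \PP^1(L)&\text{if $y$ is a non-split node,}
\end{cases}
$$
where $\varpi$ is a uniformiser of the level. In particular $\tube y$ meets $U(L)$.
\end{lemma}

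\begin{proof}
By the semistable reduction theorem \cite{DM} and Lemma \ref{field}(2), there is a level over an unramified extension of which $C$ is semistable, has a rational point, and has all points of $C\setminus U$ rational. In positive genus the minimal regular model commutes with unramified base change, so it is already semistable over the level. In genus $0$ we have $C=\PP^1$ by Lemma \ref{field}(1), and take the standard model.

Over the unramified extension, the points of $C\setminus U$ give sections through the smooth locus. Repeatedly blow up the Galois-stable set of points where two of them meet. This separates them, and keeps the model regular and semistable.

The henselisation of $\cC$ at a smooth rational point is that of the affine line at the origin. At a rational node it is that of $Q(v,w)=\varpi$, for a unimodular binary quadratic form $Q$ \cite[XV, 1.3.2]{SGA7}; here $\varpi$ is a uniformiser because $\cC$ is regular. Now apply Remark \ref{hensel}.

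In the split case $Q=vw$, and the coordinate $v$ identifies $\tube y$ with $\m\setminus\varpi\cO$. In the non-split case $Q$ is the norm form of $L_2/L$, so every solution in $L^2$ of $Q=\varpi$ lies in $\m^2$. The two points at infinity of this conic are not rational. So $\tube y$ is the set of all $L$-points of a smooth projective conic, and Lemma \ref{field}(1) applies.

In all cases $\tube y$ is infinite, so it meets $U(L)$.
\end{proof}

The next theorem is the key step. Its hypothesis concerns only the single element $\sigma$ and the points that it fixes.

\begin{theorem}\label{vanishing}
Let $\cF$ be a virtual sheaf on an $L$-variety $X$. If $t_\cF$ vanishes on $X(L)$, then $\Lambda(X,\cF)=0$. If $t^\dagger_\cF$ vanishes on $X(L)$, then $\Lambda^\dagger(X,\cF)=0$.
\end{theorem}

\begin{proof}
If $X$ is finite then $\Lambda(X,\cF)=\sum_xt_\cF(x)$, and likewise with $\dagger$. In general, by stratifying and extending by zero we may assume that $X=\A^n$. It suffices to treat $n=1$. Indeed, for the projection $f\colon\A^n\to\A^{n-1}$, that case and \eqref{push} show that $Rf_!\cF$ satisfies the hypothesis, and we conclude by induction.

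After removing finitely many points we may assume that $X$ is open in $\A^1$ and that the sheaves occurring in $\cF$ are lisse. Choose a $G$-torsor that trivialises lattices in all of them modulo $l^2$. By \eqref{average} we may replace $(X,\cF)$ by $(X_g,\pi_g^*\cF)$. The hypothesis is preserved, and now all the sheaves are small.

A connected component that is not geometrically connected contributes $0$, because $\sigma$ fixes none of its geometric components. So we are reduced to $X=U$ as in Lemma \ref{curves}, with inclusion $j\colon U\to C$ and model $\cC$. The complement of $U$ in $\cC$ is a normal crossings divisor.

Let $y\in\cC(\F_q)$, and choose $x_y\in\tube y\cap U(L)$. For a small sheaf $\mathcal G$ on $U$, the stalk $(R\Psi j_!\mathcal G)_{\bar y}$ with its Galois action depends only on $\mathcal G|_{U_y}$, and the trace on it is additive in exact sequences. Let $\mathcal A$ be a graded piece from Lemma \ref{local}. As $\mathcal A$ is lisse on the whole henselisation,
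$$
  (R\Psi j_!\mathcal A)_{\bar y}=\mathcal A_{\bar y}\otimes(R\Psi j_!\Ql)_{\bar y},
  \qquad \Tr(\Phi\,|\,\mathcal A_{\bar y})=\Tr(\Phi\,|\,\mathcal A_{\bar x_y}).
$$
Sum over the graded pieces, and then over the sheaves occurring in $\cF$. By \eqref{nearby},
$$
  \Lambda(U,\cF)=\sum_{y\in\cC(\F_q)}t_\cF(x_y)\,\Tr\bigl(\Phi\,|\,(R\Psi j_!\Ql)_{\bar y}\bigr),
$$
which proves the first claim.

For the second, Poincar\'e duality gives $\Lambda^\dagger(U,\mathcal G)=q^{-1}\Lambda(C,Rj_*\mathcal G^\vee)$. The dual $\mathcal G^\vee$ is small, and $t_{\mathcal G^\vee}=t^\dagger_{\mathcal G}$. The same computation with $Rj_*$ in place of $j_!$ yields
\[
  \Lambda^\dagger(U,\cF)=q^{-1}\sum_{y\in\cC(\F_q)}t^\dagger_\cF(x_y)\,\Tr\bigl(\Phi\,|\,(R\Psi Rj_*\Ql)_{\bar y}\bigr).\qedhere
\]
\end{proof}

\section{Counting fixed points}\label{scount}

We first construct the two characteristics, for the moment with values in $\Ql$. By Proposition \ref{elim}, every definable function $\phi\colon X(L)\to\Ql$ is a linear combination of counting functions, so $\phi=t_\cF$ for some virtual sheaf $\cF$. By Theorem \ref{vanishing},
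$$
  I(\phi)=\Lambda(X,\cF)
$$
does not depend on the choice of $\cF$. Put $\chi(S)=I(\mathbf 1_S)$, so that $I(\phi)=\int\phi\,d\chi$ by linearity. Define $\chi^\dagger$ in the same way from $t^\dagger$ and $\Lambda^\dagger$.

\begin{proposition}\label{exist}
Both $\chi$ and $\chi^\dagger$ are strong Euler characteristics, and parts \textup{(2)} and \textup{(3)} of Theorem \ref{main} hold. The statement on fibre integrals also holds for $\chi^\dagger$.
\end{proposition}

\begin{proof}
The trace formulae hold by the definition of $I$, since trace functions are definable (Proposition \ref{definable}).

Let $f\colon X\to B$ be a morphism and $\phi=t_\cF$. By \eqref{push}, the function $b\mapsto I(\phi|_{X_b})$ equals $t_{Rf_!\cF}$. So it is definable, and its integral is $I(\phi)$.

Now let $h\colon S\to T$ be definable, with $S\subset L^a$ and $T\subset L^b$, and let $\phi$ be a definable function on $S$. View $\phi$ as a function on $\A^{a+b}(L)$ supported on the graph of $h$, and apply the preceding paragraph to the two projections. Since a point has $\chi=1$, we find
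$$
  \int_S\phi\,d\chi=\int_T\Bigl(\int_{h^{-1}(t)}\phi\,d\chi\Bigr)d\chi,
$$
with definable inner integral. The case $\phi=1$ gives axiom (ii), and axiom (i) is clear. The argument for $\chi^\dagger$ is identical.
\end{proof}

\begin{proposition}\label{unique}
The characteristics $\chi$ and $\chi^\dagger$ take rational values, with $\chi(\m)=1$ and $\chi^\dagger(\m)=1/q$. Every strong Euler characteristic $e$ on $L$ with values in a field of characteristic $0$ is one of them. In particular they are independent of $l$.
\end{proposition}

\begin{proof}
Put $u=e(\m)$. Sorting points by their reduction gives $e(\cO)=qu$, $e(\cO^\times)=(q-1)u$ and $e(\PP^1(L))=(q+1)u$. As $\Lambda(\PP^1)=1+q$ and $\Lambda^\dagger(\PP^1)=1+1/q$, we get the stated values of $\chi(\m)$ and $\chi^\dagger(\m)$.

Let $D=\m\setminus\{0\}$, and cut $D\times D$ into the parts $|v|<|w|$, $|v|>|w|$ and $|v|=|w|$. Dividing one coordinate by the other identifies these with $D\times D$, $D\times D$ and $\cO^\times\times D$. Hence
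$$
  (u-1)^2=2(u-1)^2+(q-1)u(u-1),\qquad\text{that is,}\qquad(u-1)(qu-1)=0.
$$
So $u\in\{1,1/q\}$. Let $e_0$ be the one of $\chi,\chi^\dagger$ with $e_0(\m)=u$. We show by induction on $n$ that for definable $S\subset L^n$, the values $e(S)$ and $e_0(S)$ are the same rational number.

For a smooth projective geometrically connected curve $C$, Lemma \ref{curves} gives
$$
  e(C(L))=u\,\bigl(n_0+(1-q)n_++(1+q)n_-\bigr),
$$
where $n_0,n_+,n_-$ count the three kinds of points of $\cC(\F_q)$. The same holds for $e_0$. If $Y$ is any variety of dimension at most $1$, then, as $L$ is perfect, $Y(L)$ agrees up to finite sets with a disjoint union of such sets $C(L)$. So $e(Y(L))=e_0(Y(L))\in\Q$.

If $S\subset L$, write $\mathbf 1_S=\sum c_in_{Y_i}$ with $c_i\in\Q$ and $Y_i\to\A^1$ quasi-finite. Axiom (ii), applied over each level set of $n_{Y_i}$, gives $\int n_{Y_i}\,de=e(Y_i(L))$. Thus $e(S)=\sum c_i\,e(Y_i(L))$, and similarly for $e_0$. This settles $n=1$.

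For $n>1$ and $x\in L^{n-1}$, let $S_x\subset L$ be the fibre of $S$. The function $\phi(x)=e(S_x)=e_0(S_x)$ is rational-valued, and is definable by Proposition \ref{exist}. By axiom (ii) and induction,
\[
  e(S)=\sum_rr\,e(\phi^{-1}(r))=\sum_rr\,e_0(\phi^{-1}(r))=e_0(S)\in\Q.\qedhere
\]
\end{proof}

\begin{lemma}\label{integral}
The values of $\chi$ and $\chi^\dagger$ lie in $\Z[1/p]$.
\end{lemma}

\begin{proof}
Write $\mathbf 1_S$ as a combination of counting functions, and stratify so that on each stratum $X$ the corresponding sheaves are trivialised by a torsor under a finite group $G$. Then $S\cap X(L)$ is a disjoint union of sets $\pi_g(X_g(L))$. By Remark \ref{twist}, such a set has $\chi=\Lambda(X_g)/|Z|$, where $Z=Z_G(g)$.

The group $Z$ acts freely on $X_g$, commuting with $\Phi$. So $\Phi$ is an endomorphism of $R\Gamma_c(X_{g,\Kbar},\Z_l)$, which is a perfect complex of $\Z_l[Z]$-modules \cite[Rapport, \S\S4--5]{SGA4h}. The $\Z_l$-trace of an endomorphism of a finitely generated projective $\Z_l[Z]$-module is divisible by $|Z|$. Hence the rational number $\chi(S)$ lies in $\Z_l$, for every $l\ne p$. The same argument applies to $\chi^\dagger$.
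\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Parts (1)--(3) follow from Propositions \ref{exist} and \ref{unique} and Lemma \ref{integral}.

Part (4) is local at $y$, and nearby cycles commute with direct images under closed immersions and with finite extensions of the base. So we may work over a level, embed an affine neighbourhood of $y$ as a closed subscheme of $\A^n$, and extend $\cF$ by zero. This reduces us to $\cX=\PP^n$.

Let $A$ be the semilocal ring of $\cX$ at the finite set $\cX(\F_q)$. By the Chinese remainder theorem there is a monic quadratic polynomial over $A$ whose reduction is irreducible at $y$, and has two distinct roots in $\F_q$ at every other point of $\cX(\F_q)$. Its discriminant is a unit, so it defines an \'etale double cover of an open $\cU\subset\cX$ containing $\cX(\F_q)$. Let $\varepsilon$ be the corresponding sheaf of rank one on $\cU$. Frobenius acts on it by $-1$ at $y$, and by $+1$ at the other points of $\cX(\F_q)$.

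Let $\cF'$ be $\cF\otimes\varepsilon$, extended by zero from the generic fibre of $\cU$. As $\varepsilon$ is lisse on $\cU$, we have $(R\Psi\cF')_{\bar z}=(R\Psi\cF)_{\bar z}\otimes\varepsilon_{\bar z}$ for $z\in\cX(\F_q)$. So \eqref{nearby} gives
$$
  \Lambda(\PP^n,\cF)-\Lambda(\PP^n,\cF')=2\Tr\bigl(\Phi\,|\,(R\Psi\cF)_{\bar y}\bigr).
$$
On the other hand $\PP^n(L)=\cU(\cO)$, so $t_\cF-t_{\cF'}=2\cdot\mathbf 1_{\tube y}\,t_\cF$. Now apply part (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Frobenius elements are dense in $G_K$, and a class in the Grothendieck group is determined by its character, which is continuous. The second claim holds because $\chi(\emptyset)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
By Ochiai's theorems \cite{Oc}, $\Lambda(X)$ is an integer, and equals the alternating sum of the traces of $\Phi$ on the Weil--Deligne representations attached by Fontaine to the $H^i(X_{\Kbar},\Q_p)$.

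For $i>0$ the hypothesis says that $\mathrm{Fil}^1H^i_{\mathrm{dR}}(X)=H^i_{\mathrm{dR}}(X)$. In the associated filtered $(\varphi,N)$-module, the part of smallest slope is a subobject. By weak admissibility its slope is at least $1$. So the eigenvalues of $\Phi$ in degrees $i>0$ have $p$-adic valuation at least that of $q$, and $\chi(X(L))=\Lambda(X)\equiv1\bmod q$. In particular $X(L)\ne\emptyset$.

Finally, let $M/K$ be a maximal totally ramified extension. Then $G_M$ contains a Frobenius element $\sigma$ for which $q$ is the order of the residue field of $K$. The field $\Kbar^\sigma\supset M$ is totally ramified over $K$, so it equals $M$.
\end{proof}

\end{document}
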